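\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\edt}{\ed_{\mathrm{top}}}
\newcommand{\rdt}{\rd_{\mathrm{top}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}

\title{Coverings over Zariski Open Sets and the Topological Versions of Hilbert's and Klein's Resolvent Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the topological versions of Hilbert's 13th problem and of Klein's resolvent problem, in which one asks from spaces of what dimension the coverings involved can be induced once a hypersurface is removed. Every algebraic function is dominated by a tower of algebraic coverings induced from two-dimensional complexes, and one-dimensional complexes suffice exactly when it is a superposition of algebraic functions of one variable. For the general equation of degree $n$, taken in a single step, the least dimension is $\lfloor n/2\rfloor$.
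\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this article is to find out how much topology knows about the number of parameters needed to solve an algebraic equation. There are two classical ways to count them. In Klein's resolvent problem one applies a single rational transformation, and the least number of parameters is the essential dimension $\ed$. In the algebraic form of Hilbert's 13th problem one allows a tower of auxiliary equations, each with at most $d$ parameters, and the least $d$ is the resolvent degree $\rd$ (section \ref{section:formulations} contains the definitions).

Both problems are open. For the general equation of degree $n\geq 5$ Buhler and Reichstein \cite{BR} proved $\lfloor n/2\rfloor\leq\ed\leq n-3$, and Duncan \cite{Dun} showed that $\ed=4$ for $n=7$. Reichstein and Scavia \cite{RS} recently proved $\rd\leq n-2-\lfloor\sqrt{n-2}\rfloor$. Hilbert conjectured that $\rd=2,3,4$ for $n=6,7,8$, but no algebraic function with $\rd>1$ is known \cite{AS,FW}.

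Arnold \cite{Arn} proposed to obtain lower bounds from topology. An affine variety of complex dimension $d$ has the homotopy type of a $d$-dimensional complex. So the covering defined by a function of $d$ parameters is induced from such a complex, and its characteristic classes vanish above degree $d$. For formulas without division this gives strong results \cite{Arn,Lin}. Division forces one to remove an unknown hypersurface. Burda \cite{Bur} overcame this with tori that avoid any given hypersurface, and obtained a topological proof of the bound $\ed\geq\lfloor n/2\rfloor$. For towers he bounded from below the sum of the dimensions of the steps, and left open the question about the largest of them, which is Hilbert's problem.

These arguments use only one property of a function of $d$ parameters: over a Zariski open set its covering is induced from a complex of dimension $d$. Putting this property into the definitions of $\ed$ and $\rd$ gives invariants $\edt\leq\ed$ and $\rdt\leq\rd$. They are the best bounds that such arguments can produce, whether they use twisted coefficients, generalized cohomology theories or higher obstructions. Our main result is that for \emph{every} algebraic function
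$$\rdt=\min(\rd,2).$$
Thus the topological versions of Hilbert's conjectures in degrees $7$ and $8$ are false, and this approach can never prove a bound $\rd\geq 3$. On the other hand Hilbert's conjecture in degree $6$ is equivalent to its topological version. Our second result is that for the general equation of degree $n\geq5$
$$\edt=\lfloor n/2\rfloor,$$
so Burda's tori already detect the whole topological obstruction in Klein's problem. We do not settle the algebraic problems themselves: the inducing maps that we construct are only continuous.

Sections \ref{section:notations}--\ref{section:primes} are topological. In section \ref{section:profinite} we show that a covering can be induced from a space of small dimension if it lifts to a profinite group of small cohomological dimension. In section \ref{section:primes} we show that in a certain range of dimensions it is enough to treat the Sylow subgroups separately.

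Sections \ref{section:formulations}--\ref{section:universal} contain the applications. The inequality $\rdt\leq2$ is proved in section \ref{section:towers} by induction on the number of variables. The idea is to treat all variables but one as algebraically closed constants, which costs only an auxiliary function of fewer variables. Tsen's theorem is used in a related way, for a single step of an algebraic construction, in \cite{RS}. Section \ref{section:graphs} deals with dimension one, and section \ref{section:universal} with Klein's problem.

\section{Notations}
\label{section:notations}

\subsection{Spaces and their dimensions}

As in \cite{Bur}, our spaces have the homotopy type of CW-complexes and admit universal coverings, and a space has \textit{dimension at most $k$} if the complex can be chosen of dimension at most $k$. Varieties are complex and carry the classical topology. By the Andreotti--Frankel theorem \cite{AF} a smooth affine variety of complex dimension $m$ is a space of dimension at most $m$. So if a finite group $G$ acts freely on such a variety, the variety is $G$-homotopy equivalent to a free $G$-complex of dimension at most $m$.

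We use the following facts of equivariant obstruction theory \cite[Chapter II]{tD}. Let $X$ be a free $G$-complex.
\begin{itemize}
\item If $\dim X\leq k$ and $Y$ is a $(k-1)$-connected $G$-space, there is a $G$-map $X\to Y$.
\item If a $G$-map $Y\to Z$ is $r$-connected as a map of spaces, the map $[X,Y]^G\to[X,Z]^G$ of equivariant homotopy classes is onto for $\dim X\leq r$ and bijective for $\dim X<r$.
\item If $Y$ is simply connected, a $G$-map from the $j$-skeleton of $X$ to $Y$, $j\geq2$, has an obstruction class in $H^{j+1}(X/G,\pi_j(Y))$, natural under cellular maps. If it vanishes, the map can be changed on the $j$-cells so that it extends to the $(j+1)$-skeleton.
\end{itemize}

\subsection{Coverings and equivariant maps}

Let $E_k(G)$ be the join of $k+1$ copies of the finite group $G$. It is a free $G$-complex of dimension $k$, and it is $(k-1)$-connected. The next lemma goes back to Schwarz \cite{Sch}.

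\begin{lemma}
\label{lemma:join}
Let $\xi$ be a finite covering over a connected space $U$, with monodromy group $G$ and associated Galois covering $\tilde U\to U$. The following are equivalent:
\begin{enumerate}
\item $\xi$ can be induced from a covering over a space of dimension at most $k$;
\item $\tilde U$ admits a $G$-map to a free $G$-complex of dimension at most $k$;
\item $\tilde U$ admits a $G$-map to $E_k(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be induced by $f:U\to Y$, where $Y$ is a connected complex of dimension at most $k$. Replacing $Y$ by its covering with fundamental group $f_*\pi_1(U)$, we may assume that $f_*$ is onto (compare \cite[Section 5]{Bur}). Then the covering over $Y$ also has monodromy group $G$, and $f$ lifts to a $G$-map of the Galois coverings. So 1 implies 2. Since $E_k(G)$ is $(k-1)$-connected, 2 implies 3. Finally $\xi=\tilde U\times_G\Phi$, where $\Phi$ is the fiber of $\xi$. A $G$-map $\tilde U\to E_k(G)$ therefore induces $\xi$ from $E_k(G)\times_G\Phi\to E_k(G)/G$.
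\end{proof}

\section{Coverings that lift to a profinite group}
\label{section:profinite}

The cohomology of a non-trivial finite group does not vanish in high degrees, while that of a profinite group may. The following theorem turns such vanishing into a statement about finite coverings.

\begin{theorem}
\label{theorem:profinite}
Let $k\geq 2$, and let $\Gamma$ be a profinite group such that $H^j(\Gamma,A)=0$ for all $j>k$ and all discrete $\Gamma$-modules $A$. Let $\rho:\Gamma\to G$ be a continuous homomorphism to a finite group. Then for every $m$ there is an open normal subgroup $N\subset\ker\rho$ such that, with $Q=\Gamma/N$ acting on $E_k(G)$ through $\rho$, every free $Q$-complex of dimension at most $m$ admits a $Q$-map to $E_k(G)$.
\end{theorem}

\begin{proof}
For a finite group $Q$ let $EQ$ be the contractible free $Q$-complex realizing the simplicial set whose $j$-simplices are the elements of $Q^{j+1}$. A homomorphism $Q'\to Q$ induces an equivariant cellular map $EQ'\to EQ$. Every free $Q$-complex of dimension at most $m$ maps equivariantly to the skeleton $EQ^{(m)}$. So it is enough to find $N$ and a $Q$-map $EQ^{(m)}\to E_k(G)$. We use induction on $m$.

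For $m\leq k$ we take $N=\ker\rho$ and use that $E_k(G)$ is $(k-1)$-connected.

Suppose that $f:EQ^{(m)}\to E_k(G)$ has been constructed for some $m\geq k$ and $Q=\Gamma/N$. As $k\geq2$, the space $E_k(G)$ is simply connected, so $A=\pi_m(E_k(G))$ is a $G$-module, and hence a discrete $\Gamma$-module. The map $f$ has an obstruction class $o\in H^{m+1}(Q,A)$. Since $m+1>k$, we have
$$\varinjlim_{N'}H^{m+1}(\Gamma/N',A)=H^{m+1}(\Gamma,A)=0,$$
where $N'$ runs over the open normal subgroups of $\Gamma$ contained in $N$. So $o$ pulls back to zero for some $Q'=\Gamma/N'$. This pullback is the obstruction class of the composition $EQ'^{(m)}\to EQ^{(m)}\to E_k(G)$. After a change on the $m$-cells, the composition therefore extends to a $Q'$-map $EQ'^{(m+1)}\to E_k(G)$.
\end{proof}

\begin{remark}
The modules $A$ that occur in the proof are not torsion modules. This is why a group of cohomological dimension one will lead to complexes of dimension two.
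\end{remark}

\section{Inducing coverings one prime at a time}
\label{section:primes}

\"Ozaydin \cite{Oz} used the transfer to Sylow subgroups to kill the first obstruction to an equivariant map. We need to kill all the obstructions. For this we apply the transfer to the stable Euler class, which is a complete obstruction in the range below (see \cite{CJ,KW}). We include the whole argument.

\begin{theorem}
\label{theorem:transfer}
Let $G$ be a non-trivial finite group and $k\geq2$. Let $X$ be a free $G$-complex of dimension $m\leq 2k-1$, and let $Y$ be a $(k-1)$-connected $G$-complex. Suppose that for every prime $p$ dividing $|G|$ there is a $G_p$-map $X\to Y$, where $G_p$ is a Sylow $p$-subgroup. Then there is a $G$-map $X\to Y$.
\end{theorem}

\begin{proof}
Let $SY$ be the unreduced suspension. Its poles $s_0,s_1$ are fixed by $G$, and we take $s_0$ as the base point. For a based $G$-complex $B$ let $h(B)$ be the group of $G$-equivariant stable homotopy classes of maps $B\to SY$. Let $e\in h(X_+)$ be the class of the map that sends all of $X$ to $s_1$.

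We first show that $e=0$. The groups $h(B)$ are modules over the Burnside ring of $G$, naturally in $B$. Restriction to a subgroup $H$ followed by the transfer is multiplication by $[G/H]$, and on $h(G_+\wedge S^j)=\pi_j^s(SY)$ the element $[G/H]$ acts as the integer $[G:H]$ (see \cite{LMS}).

A $G_p$-map $f:X\to Y$ gives the $G_p$-homotopy $(x,t)\mapsto[f(x),t]$ between the constant maps to $s_0$ and $s_1$. So $e$ restricts to zero on $G_p$, and $[G/G_p]\,e=0$. The indices $[G:G_p]$ have no common factor. Choose integers $a_p$ with $\sum a_p[G:G_p]=1$ and put
$$v=1-\sum_p a_p[G/G_p].$$
Then $ve=e$, and $v$ acts as zero on $h(G_+\wedge S^j)$ for all $j$. If $x\in h(X_+)$ vanishes on the skeleton $X^{(j-1)}$, then its restriction to $X^{(j)}$ comes from $X^{(j)}/X^{(j-1)}$, which is a wedge of copies of $G_+\wedge S^j$. Hence $vx$ vanishes on $X^{(j)}$. It follows that $v^{m+1}$ annihilates $h(X_+)$, and $e=v^{m+1}e=0$.

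Now we desuspend. The space $SY$ is $k$-connected, so by Freudenthal's theorem the map $SY\to\Omega^V\Sigma^V SY$ is $(2k+1)$-connected for every real representation $V$ of $G$. As $X$ is free and $m\leq 2k$, the equality $e=0$ implies that the two constant maps $X\to SY$ are $G$-homotopic. Such a homotopy is a $G$-map from $X$ to the space $\Pi$ of paths in $SY$ from $s_0$ to $s_1$. The $G$-map $Y\to\Pi$ that sends $y$ to the path $t\mapsto[y,t]$ is $(2k-1)$-connected, again by Freudenthal's theorem. Since $m\leq 2k-1$, the map $X\to\Pi$ lifts up to homotopy to a $G$-map $X\to Y$.
\end{proof}

\section{Hilbert's and Klein's Resolvent Problems}
\label{section:formulations}

\subsection{Formulation}

By a \textit{function field} we mean a finitely generated extension $K$ of $\C$. A \textit{model} of $K$ is a smooth affine variety with function field $K$. We identify an algebraic function with the finite extension $L/K$ that it generates, and call $\trdeg K$ its number of variables. Composita are taken inside a fixed algebraic closure. Over every small enough model $U$ of $K$ the extension $L/K$ defines a connected finite covering. Its monodromy group is the Galois group of the normal closure of $L/K$.

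\begin{definition}
The \textbf{essential dimension} $\ed(L/K)$ is the least transcendence degree of a subfield $\C\subset F\subset K$ such that $L=F'\otimes_FK$ for a finite extension $F'/F$.

The \textbf{topological essential dimension} $\edt(L/K)$ is the least $k$ such that, over some model of $K$, the covering defined by $L/K$ can be induced from a covering over a space of dimension at most $k$.
\end{definition}

The second property survives shrinking the model, so it can be tested on the Zariski open subsets of any given variety with function field $K$.

\begin{definition}
A tower of finite extensions $K=K_0\subset K_1\subset\ldots\subset K_s$ \textbf{dominates} $L/K$ if $L\subset K_s$. The \textbf{resolvent degree} $\rd(L/K)$ is the least $d$ such that $L/K$ is dominated by a tower with $\ed(K_i/K_{i-1})\leq d$ for all $i$. The \textbf{topological resolvent degree} $\rdt(L/K)$ is defined in the same way with $\edt$ in place of $\ed$.
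\end{definition}

The definition of $\rd$ is that of Brauer \cite{Br} and of Arnold and Shimura \cite{AS}. In the definition of $\rdt$ the tower is still algebraic and only algebraic hypersurfaces may be removed. The one relaxation is that the maps inducing its steps need not be algebraic.

The \textit{universal algebraic function} of degree $n$ is the root of
$$z^n+x_1z^{n-1}+\ldots+x_n=0$$
over $\C(x_1,\ldots,x_n)$. The topological versions of Hilbert's and Klein's problems are:

\begin{question}
\label{question:hilbert}
How large can $\rdt$ be? Is it equal to $3$ for the universal function of degree $7$?
\end{question}

\begin{question}
\label{question:klein}
What is $\edt$ for the universal function of degree $n$?
\end{question}

\subsection{From Algebra to Topology}

\begin{lemma}
\label{lemma:basic}
Let $L/K$ be a finite extension of function fields.
\begin{enumerate}
\item $\edt(L/K)$ does not change when $L$ is replaced by its normal closure, and does not increase when $L$ is replaced by a subextension.
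\item $\edt(LK'/K')\leq\edt(L/K)$ for every function field $K'\supset K$.
\item $\edt(L/K)\leq\ed(L/K)\leq\trdeg K$. In particular $\rdt\leq\rd$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first half of 1 follows from lemma \ref{lemma:join}. So in the rest of 1 and in 2 we may assume that $L/K$ is Galois with group $G$, and that there is a $G$-map $\tilde U\to E_k(G)$, where $\tilde U\to U$ is the covering defined by $L/K$ and $k=\edt(L/K)$. For a subgroup $H$ the covering $\tilde U/H\to U$ is induced from $E_k(G)/H\to E_k(G)/G$, which proves 1.

The extension $LK'/K'$ is Galois with a group $G'\subset G$. Over a small enough model of $K'$ its covering space maps $G'$-equivariantly to $\tilde U$, and hence to the free $G'$-complex $E_k(G)$. Lemma \ref{lemma:join} gives 2.

Finally $\edt(F'/F)\leq\trdeg F$ by the Andreotti--Frankel theorem, and 3 follows from 2.
\end{proof}

\section{Every algebraic function is dominated by a tower of two-dimensional coverings}
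\label{section:towers}

We now answer question \ref{question:hilbert}.

\begin{theorem}
\label{theorem:main}
Let $L/K$ be an algebraic function of $m$ variables. Let $k_1\geq1$ and $k_2,\ldots,k_s\geq2$ be integers with
$$k_1+(k_2-1)+\ldots+(k_s-1)\geq m.$$
Then $L/K$ is dominated by a tower $K=K_0\subset\ldots\subset K_s$ with $\edt(K_i/K_{i-1})\leq k_i$ for all $i$. In particular
$$\rdt(L/K)\leq 2,$$
and for $m\geq2$ a tower of $m-1$ steps is enough.
\end{theorem}

The inductive step is the following lemma.

\begin{lemma}
\label{lemma:step}
Let $k\geq 2$, and let $F\subset K$ be function fields with $\trdeg_FK\leq k-1$. For every finite extension $L/K$ there is a finite extension $F'/F$ such that
$$\edt(LF'/KF')\leq k.$$
\end{lemma}

\begin{proof}
By lemma \ref{lemma:basic} we may assume that $L/K$ is Galois with group $G$. Put $m=\trdeg_\C K$. Let $\overline F$ be the algebraic closure of $F$, let $\Omega=K\overline F$, and let $\Gamma$ be the absolute Galois group of $\Omega$. Restriction to $L$ is a homomorphism $\rho:\Gamma\to G$.

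The field $\Omega$ has transcendence degree at most $k-1$ over the algebraically closed field $\overline F$. Therefore $\Gamma$ has cohomological dimension at most $k-1$ \cite[II.4.2]{Ser}; for $k=2$ this is a consequence of Tsen's theorem. The strict cohomological dimension exceeds the cohomological dimension by at most one \cite[I.3.2]{Ser}. So $H^j(\Gamma,A)=0$ for $j>k$ and all discrete modules $A$.

Apply theorem \ref{theorem:profinite} to $\Gamma$, $\rho$ and $m$. The resulting group $Q=\Gamma/N$ is the Galois group of a finite extension $\Omega(\theta)/\Omega$, and $L\subset\Omega(\theta)$ because $N\subset\ker\rho$.

Next we descend this extension. Choose a finite extension $F'/F$ so large that the coefficients of the minimal polynomial of $\theta$ over $\Omega$ lie in $KF'$, and that all its roots, as well as $L$, lie in $M=KF'(\theta)$. Then $M/KF'$ is Galois with group $Q$, and $Q$ acts on $L$ through $\rho$. Thus $H=\rho(Q)$ is the Galois group of $LF'/KF'$.

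Take a model $U$ of $KF'$ over which $M$ defines a covering $\hat U\to U$. The variety $\hat U$ is smooth and affine of complex dimension $m$, so it is equivalent to a free $Q$-complex of dimension at most $m$. By the choice of $Q$ there is a $Q$-map $\hat U\to E_k(G)$. The kernel of $Q\to H$ acts trivially on the target, so this map factors through the quotient $\tilde U$ of $\hat U$ by that kernel. Now $\tilde U\to U$ is the covering defined by $LF'/KF'$, and we have an $H$-map from $\tilde U$ to the free $H$-complex $E_k(G)$. Lemma \ref{lemma:join} completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem:main}]
We use induction on $s$, for all functions at once. For $s=1$ we take $K_1=L$, since $\edt(L/K)\leq m\leq k_1$.

Let $s>1$. Choose a function field $F\subset K$ of transcendence degree $\max(0,m-k_s+1)$. Lemma \ref{lemma:step} gives a finite extension $F'/F$ with $\edt(LF'/KF')\leq k_s$. We have
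$$\trdeg F\leq k_1+(k_2-1)+\ldots+(k_{s-1}-1).$$
So by induction $F'/F$ is dominated by a tower $F=F_0\subset\ldots\subset F_{s-1}$ with $\edt(F_i/F_{i-1})\leq k_i$. Put $K_i=KF_i$ for $i<s$ and $K_s=LK_{s-1}$. Part 2 of lemma \ref{lemma:basic} gives $\edt(K_i/K_{i-1})\leq k_i$ for $i<s$. It gives the same for $i=s$, because $K_{s-1}\supset KF'$.
\end{proof}

\begin{remark}
Let $\tilde U\to U$ be the Galois covering of a step with $k_i=2$, and let $G$ be its group. Then the map $H^j(G,A)\to H^j(U,A)$ is zero for every $G$-module $A$ and every $j\geq3$, once $U$ is small enough. Moreover, by the Godeaux--Serre construction \cite{Ser2}, $G$ acts freely on a simply connected smooth projective surface $S$. There is a $G$-map $E_2(G)\to S$, so the step is induced from the unramified covering $S\to S/G$ by a continuous map $U\to S/G$. In this sense each step is an algebraic function of two variables with a continuous substitution.
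\end{remark}

\begin{remark}
The torus argument of \cite[Sections 6 and 9]{Bur} shows that every tower as in theorem \ref{theorem:main} that dominates $\sqrt{x_1}+\ldots+\sqrt{x_m}$ has $k_1+\ldots+k_s\geq m$. So, up to one unit per step, this necessary condition is sufficient for all functions of $m$ variables.
\end{remark}

\section{Coverings induced from graphs}
\label{section:graphs}

In dimension one the relaxation from algebraic to continuous maps gains nothing. This follows from the known fact that free quotients of the fundamental group of a variety come from maps to curves \cite{Ara,Bau}. We use it in the following form \cite[Section V]{Ara}. Let $U$ be a smooth quasi-projective variety, and let $\Sigma(U)$ be the algebraic set of characters $\chi\in\Hom(\pi_1(U),\C^*)$ with $H^1(U,\C_\chi)\neq0$. Then every positive-dimensional irreducible component of $\Sigma(U)$ through the trivial character equals $f^*\Hom(\pi_1(C),\C^*)$ for a morphism $f:U\to C$ onto a smooth curve, with connected general fiber.

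\begin{lemma}
\label{lemma:graph}
If $\edt(L/K)\leq1$, then $\ed(L/K)\leq1$.
\end{lemma}

\begin{proof}
Let the covering over a model $U$ be induced from a graph. Then its monodromy factors through a surjection $\varphi:\pi_1(U)\to\Lambda$, where $\Lambda$ is a finitely generated free group. If $\Lambda$ is cyclic, $L$ is generated by one radical and we are done. So let $\Lambda$ have rank at least two.

For every character $\chi$ of $\Lambda$ we have $H^1(\Lambda,\C_\chi)\neq0$, as the Euler characteristic is negative. This group embeds in the first cohomology of $U$ because $\varphi$ is onto. Hence the torus $\varphi^*\Hom(\Lambda,\C^*)$ lies in $\Sigma(U)$, and therefore in $f^*\Hom(\pi_1(C),\C^*)$ for some $f:U\to C$ as above.

Choose a Zariski open set $C'\subset C$ over which $f$ is a locally trivial fibration with connected fiber $\Phi$, and put $U'=f^{-1}(C')$. The sequence
$$\pi_1(\Phi)\to\pi_1(U')\to\pi_1(C')\to1$$
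is exact, and $\pi_1(U')\to\pi_1(U)$ is onto. So the image $R$ of $\pi_1(\Phi)$ in $\Lambda$ is a finitely generated normal subgroup. All characters of $\Lambda$ are trivial on $R$, so $R$ lies in the commutator subgroup and has infinite index. A finitely generated normal subgroup of infinite index in a free group is trivial. Thus the monodromy over $U'$ factors through $\pi_1(C')$. By the Riemann existence theorem the covering over $U'$ is the pullback of an algebraic covering of the curve $C'$.
\end{proof}

\begin{theorem}
\label{theorem:formula}
For every algebraic function, $\rdt(L/K)=\min(\rd(L/K),2)$.
\end{theorem}

\begin{proof}
Both sides vanish exactly when $L=K$. Lemma \ref{lemma:basic} and theorem \ref{theorem:main} give $\rdt\leq\min(\rd,2)$. If $\rdt=1$, then lemma \ref{lemma:graph}, applied to each step of a tower, gives $\rd=1$.
\end{proof}

Since $\rd\leq2$ for the universal function of degree $6$ (see \cite{FW}), we obtain:

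\begin{corollary}
Hilbert's conjecture that $\rd=2$ for the universal function of degree $6$ is equivalent to the statement that $\rdt=2$ for this function. The topological versions of his conjectures in degrees $7$ and $8$ are false.
\end{corollary}

\section{The universal algebraic function in a single step}
\label{section:universal}

For a finite group $G$ let $r(G)$ be the least $r$ such that every Sylow subgroup of $G$ has a faithful complex representation of dimension at most $r$.

\begin{theorem}
\label{theorem:onestep}
An algebraic function of $m$ variables with monodromy group $G$ satisfies
$$\edt\leq\max\left(r(G),\ \lfloor m/2\rfloor+1\right).$$
\end{theorem}

\begin{proof}
Denote the right side by $k$. We may assume that the extension $L/K$ is Galois and non-trivial, and that $m\geq2$. Then $k\geq2$ and $m\leq 2k-1$. Let $\tilde U\to U$ be the covering defined by $L/K$.

Fix a Sylow subgroup $G_p$, a faithful representation $W$ of $G_p$ with $\dim W\leq k$, and a non-empty invariant affine open set $W^\circ\subset W$ on which $G_p$ acts freely. By Galois descent the $L$-vector space $L\otimes_\C W$ has a basis of $G_p$-invariant elements. These are equivariant rational maps $\tilde U\dashrightarrow W$, and at a general point their values form a basis of $W$. So some linear combination of them takes a value in $W^\circ$. After shrinking $U$ it becomes a $G_p$-morphism $\tilde U\to W^\circ$. The variety $W^\circ$ is equivalent to a free $G_p$-complex of dimension at most $k$, so it admits a $G_p$-map to $E_k(G)$.

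Having done this for each prime dividing $|G|$, we have a model $U$ with $G_p$-maps $\tilde U\to E_k(G)$ for all $p$. As $\tilde U$ is equivalent to a free $G$-complex of dimension at most $m$, theorem \ref{theorem:transfer} gives a $G$-map $\tilde U\to E_k(G)$. Now apply lemma \ref{lemma:join}.
\end{proof}

\begin{lemma}
\label{lemma:sylow}
For $n\geq4$ we have $r(S_n)\leq\lfloor n/2\rfloor$ and $r(A_n)\leq2\lfloor n/4\rfloor$.
\end{lemma}

\begin{proof}
With $q=\lfloor n/p\rfloor$, the subgroup $\Z_p\wr S_q$ of $S_n$ has index prime to $p$ and a faithful monomial representation of dimension $q$. This proves the first bound. It also proves the second one for odd $p$, since $\lfloor n/3\rfloor\leq2\lfloor n/4\rfloor$, and for $p=2$ when $n\equiv0,1\pmod4$. If $n\equiv2,3\pmod4$, then $S_{n-2}$ embeds in $A_n$ with odd index $n(n-1)/2$, and $\lfloor(n-2)/2\rfloor=2\lfloor n/4\rfloor$.
\end{proof}

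We can now answer question \ref{question:klein}. The lower bounds in the next theorem are Burda's \cite[Section 9]{Bur}; we repeat the argument to show that it applies to $\edt$.

\begin{theorem}
\label{theorem:universal}
Let $n\geq5$. The universal algebraic function of degree $n$ has
$$\edt=\lfloor n/2\rfloor.$$
After the square root of the discriminant is adjoined to the base field, it has $\edt=2\lfloor n/4\rfloor$ if $n\not\equiv3\pmod4$. If $n\equiv3\pmod4$, the value is $2\lfloor n/4\rfloor$ or $2\lfloor n/4\rfloor+1$.
\end{theorem}

\begin{proof}
The normal closure of the function is $L/L^G$, where $L=\C(z_1,\ldots,z_n)$ is the field of the roots and $G=S_n$ or $A_n$.

The cross-ratios of the roots generate a subfield $L_0$ of transcendence degree $n-3$ on which $G$ acts faithfully \cite{BR}. So $L=L_0L^G$, and $\edt(L/L^G)\leq\edt(L_0/L_0^G)$ by lemma \ref{lemma:basic}. Theorem \ref{theorem:onestep} bounds this by
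$$\max\left(r(G),\lfloor(n-1)/2\rfloor\right).$$
With lemma \ref{lemma:sylow} this gives all the upper bounds.

For the lower bounds take a subgroup $A\cong\Z_2^r$ of $G$. For $S_n$ it is generated by $r=\lfloor n/2\rfloor$ disjoint transpositions. For $A_n$ it is a product of $\lfloor n/4\rfloor$ Klein four-groups, and $r=2\lfloor n/4\rfloor$. Suppose that a $G$-invariant Zariski open set $\{f\neq0\}\subset\C^n$ admits a $G$-map to $E_k(G)$. Choose linear coordinates $y_i$ on $\C^n$ in which $A$ is diagonal. For suitable radii $\epsilon_i$, one monomial of $f$ is larger in modulus than the sum of the others on the torus $T=\{|y_i|=\epsilon_i\}$. Then $T\subset\{f\neq0\}$, and there is an $A$-map $T\to E_k(G)$. Thus the connected covering $T\to T/A$ over a torus, with monodromy group $\Z_2^r$, is induced from a space of dimension $k$. By \cite[Section 6]{Bur} a covering over a torus can be so induced only if $k$ is at least the rank of its monodromy group. Hence $k\geq r$.
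\end{proof}

\begin{example}
For $n=7$ we get $\edt=3$, while $\ed=4$ by \cite{Dun}. Consider also the equation of Hilbert's 13th problem,
$$z^7+az^3+bz^2+cz+1=0,$$
and adjoin the square root of its discriminant. We obtain a function of three variables with monodromy in $A_7$, and $r(A_7)\leq2$. By theorem \ref{theorem:onestep} its covering is induced, over a Zariski open set, from a two-dimensional complex. So here one square root is the only auxiliary function needed.
\end{example}

\begin{example}
The gap between $\edt$ and $\ed$ can be exponential. Let $G$ be an extraspecial group of order $p^{2r+1}$ with center $Z$, and let $W$ be a faithful representation. The extension $\C(W)/\C(W)^G$ has $\ed=p^r$ by the theorem of Karpenko and Merkurjev \cite{KM}. We claim that $\edt\leq4r+1$.

By \cite{Sch}, a Galois covering maps to $E_k(G)$ if and only if its base is a union of $k+1$ open sets over which it has sections. Over a small model $U$ the coverings $\tilde U/Z\to U$ and $\tilde U\to\tilde U/Z$ are given by $2r$ radicals and by one radical. So they are induced from tori of dimensions $2r$ and $1$. Composing their sections, we cover $U$ by $2(2r+1)$ open sets over which $\tilde U\to U$ has sections.
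\end{example}

\end{document}
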